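\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\kb}{\bar\kappa}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\nnn}[1]{{|\!|\!| #1 |\!|\!|}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Chaining along martingales]{Chaining along martingales\\
and the norms of Gaussian matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Van Handel's contraction principle yields dimension-free bounds for
Gaussian matrices with positive semidefinite coefficients. We extend the
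principle to metrics that move with the partition, and combine it with an
interpolation argument along a martingale. On $2$-convex bodies, this
removes the positivity assumption and replaces the leading term of the
bound by the optimal one. For the spectral norm, we show that the dual
Sudakov inequality can be reversed up to the usual variance parameters,
for every Gaussian matrix. We also prove the inequality
$\E\|X\|\le\|X_{\rm free}\|+Cv(X)\sqrt{\log d}$ asked for by Bandeira,
Boedihardjo and van Handel, and deduce a dimension-free Rudelson
inequality for coefficients of any rank. Examples show that several
stronger statements are false.
\end{abstract}

\maketitle

\section{Introduction}

Every centered symmetric Gaussian matrix can be written as
$$
 X=\sum_{k=1}^m g_kA_k,
$$
where the $A_k\in\R^{d\times d}$ are symmetric and $g=(g_k)$ is a standard
Gaussian vector. Its operator norms are suprema of the Gaussian process
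$x\mapsto\langle x,Xx\rangle$, and are therefore determined in principle
by the generic chaining \cite{Tal14}. Put
$$
 Q(u,w):=(\langle u,A_kw\rangle)_{k\le m},\qquad
 \|u\|_w:=|Q(u,w)|,\qquad \nnn{x}:=|Q(x,x)|^{1/2},
$$
where $|\cdot|$ is the Euclidean norm. The natural distance between $x$ and
$y$ is $\|x-y\|_{x+y}$. Thus the geometry changes from one point of the
index set to the next, and this is what makes it hard to chain.

In \cite{vH18}, van Handel introduced a contraction principle that bounds
chaining functionals by local entropy estimates. His main result on random
matrices is the following application of it (the notation is recalled in
section \ref{sec:defn}).

\begin{thm}[{\cite[Theorem 7.3]{vH18}}]\label{thm:vh}
Let $B$ be $2$-convex with constant $\eta$, and let $A_1,\ldots,A_m$ be
positive semidefinite. Then for $T\subseteq B$
$$
 \E\sup_{x\in T}\langle x,Xx\rangle\lesssim
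 \frac1{\sqrt\eta}\sup_{w\in T}
 \Bigg[\sum_{n\ge0}2^ne_n(B,\|\cdot\|_w)^2\Bigg]^{1/2}
 +\gamma_{4,2}(T,\nnn{\cdot})^2 .
$$
\end{thm}

Two issues are left open in \cite[section 7]{vH18}. The first is whether
positivity can be dropped. The second concerns the leading term, which is
only an upper estimate for the suprema of the linear processes
$u\mapsto\langle u,Xw\rangle$. One would like to have these suprema
themselves, but the contraction principle does not provide them.

We resolve both issues for $2$-convex index sets. Let $\|\cdot\|_*$ be the
norm dual to that of $B$, and let $\|u\|_\sim:=\sup_{w\in B}\|u\|_w$. A
special case of our main result, Theorem~\ref{thm:main}, is that for
\emph{arbitrary} symmetric coefficients
\begin{equation}\label{eq:intro1}
 \E\sup_{u,w\in B}\langle u,Xw\rangle\lesssim
 \frac1\eta\Big\{\sup_{w\in B}\E\|Xw\|_*
 +\sup_{n\ge0}2^{n/2}e_n(B,\|\cdot\|_\sim)\Big\}.
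\end{equation}
The first term in braces is also a lower bound. The idea of the proof is
to chain along the conditional expectations of the maximizer, and to
measure each cell in the norm attached to its barycenter. As the
barycenters form a martingale, changing the norm has no cost to first
order.

For the spectral norm we obtain a two-sided result. Let
$$
 \sigma(X):=\Big\|\sum_kA_k^2\Big\|^{1/2},\qquad
 v(X):=\sup_{|a|\le1}\Big\|\sum_ka_kA_k\Big\|_{\HS},
$$
and let $W(X):=\sup_n2^{n/2}e_n(B_2^m,\,a\mapsto\|\sum_ka_kA_k\|)$ be the
lower bound supplied by the dual Sudakov inequality. Theorem
\ref{thm:spec} shows that
\begin{equation}\label{eq:intro2}
 \sigma(X)+W(X)\lesssim\E\|X\|\lesssim\sigma(X)+W(X)+v(X).
\end{equation}
Up to the variance parameters, the norm of any Gaussian matrix is
therefore determined by a covering number at a single scale. The term
$v(X)$ cannot be omitted.

Finally, we give bounds in which no entropy numbers appear. Let
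$X_{\rm free}$ be obtained from $X$ by replacing the $g_k$ with free
semicircular variables. Theorem \ref{thm:free} implies
\begin{equation}\label{eq:intro3}
 \E\|X\|\le\|X_{\rm free}\|+\big(4+2\sqrt{2\log d}\,\big)\,v(X),
\end{equation}
and Theorem \ref{thm:dimfree} is a dimension-free counterpart. It removes
the rank-one assumption from the dimension-free Rudelson inequality of
\cite[Theorem 7.1]{vH18}.

Let us describe the closest earlier work. The questions in \cite{vH18}
were motivated by Lata{\l}a's conjecture on matrices with independent
entries. It was proved in \cite{LvHY18} and extended to $\ell_p\to\ell_q$
norms in \cite{LS25}. Recently Bednorz, Martynek and Meller \cite{BMM26}
(in a candidate proof of a sharp $\ell_p\to\ell_q$ bound) and Dai and Wang
\cite{DW26} (for tensors) treated independent entries by the contraction
principle. They bound $\gamma_2$ by a Hilbert--Schmidt norm plus a
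$\gamma_{2,2}$ functional, for coordinatewise maps on products of
Euclidean balls. The Euclidean case of \eqref{eq:intro1} has the same
shape, for general covariances. The optimal leading term on other bodies
and the reverse inequality \eqref{eq:intro2} have no counterpart there.

Bandeira, Boedihardjo and van Handel \cite{BBvH23} proved
\eqref{eq:intro3} with an error of order
$v^{1/2}\sigma^{1/2}(\log d)^{3/4}$, and asked whether $v\sqrt{\log d}$
suffices. The best previous answer is due to Bandeira, Kunisky,
Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW26}. They obtain
$\E\|X\|\lesssim\sigma+v\sqrt{\log d}$, even with a smaller parameter in
place of $v$, but their comparison with $\|X_{\rm free}\|$ has an
additional error of order $\sigma^{1/3}(v^2\log d)^{1/3}$.

The plan of the paper is as follows. Section \ref{sec:defn} collects
notation and standard facts. Section \ref{sec:contr} extends the
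contraction principle, and section \ref{sec:convex} uses it to prove the
main result. Sections \ref{sec:spec} and \ref{sec:explicit} are devoted to
\eqref{eq:intro2} and to the explicit bounds. In section \ref{sec:disc} we
show that the optimal leading term cannot be achieved on arbitrary index
sets, and that the literal extension of \cite[Corollary 7.4]{vH18} to
indefinite coefficients is false.

\section{Basic definitions and notation}\label{sec:defn}

We write $a\lesssim b$ if $a\le Cb$ with $C$ universal, and $a\asymp b$ if
also $b\lesssim a$. The spectral norm is $\|\cdot\|$, and $B_2^d$ is the
Euclidean unit ball.

For a subset $S$ of a pseudometric space, $e_n(S,d)$ is the infimum of the
radii $r$ for which $S$ is covered by fewer than $2^{2^n}$ balls of radius
$r$. If $0<b<e_n(S,d)$, then $S$ contains $2^{2^n}$ points at mutual
distances greater than $b$. An increasing sequence $(\mathcal C_n)$ of
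partitions of $T$ is \emph{admissible} if $|\mathcal C_n|<2^{2^n}$. The cell
containing $x$ is $C_n(x)$, and
$$
 \gamma_{\alpha,p}(T,d):=\inf_{(\mathcal C_n)}\sup_{x\in T}
 \Bigg[\sum_{n\ge0}\big(2^{n/\alpha}\diam(C_n(x),d)\big)^p\Bigg]^{1/p},
 \qquad\gamma_\alpha:=\gamma_{\alpha,1}.
$$

A symmetric convex body $B$ with norm $\|\cdot\|_B$ is \emph{$2$-convex}
with constant $\eta>0$ if
\begin{equation}\label{eq:cvx}
 \Big\|\frac{x+y}2\Big\|_B^2\le\frac{\|x\|_B^2+\|y\|_B^2}2-\eta\|x-y\|_B^2
 \quad\text{for all }x,y.
\end{equation}
Then $\eta\le\frac14$. This agrees with the definition in
\cite[section 5.3]{vH18} up to a universal factor in $\eta$.

We use Gaussian concentration, the equivalence of moments of Gaussian
seminorms, and Sudakov's inequality
$\E\max_{i\le J}\langle a_i,g\rangle\gtrsim\sqrt{\log J}\min_{i\ne j}|a_i-a_j|$.
We also need two facts that hold for every seminorm $N$:
\begin{align}
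 \sup_n2^{n/2}e_n(B_2^m,N)&\lesssim\E N(g),\label{eq:dualsud}\\
 \gamma_{2,2}(B,N)&\lesssim\eta^{-1/2}\sup_n2^{n/2}e_n(B,N).\label{eq:g22}
\end{align}
The first is the dual Sudakov inequality \cite[Lemma 8.3.6]{Tal14}. The
second holds for $2$-convex $B$ by \cite[Theorem 4.1.4]{Tal14} or
\cite[Theorem 5.8]{vH18}.

The next two lemmas are standard; part (a) of the first goes back to
Pisier \cite{Pis75}.

\begin{lem}\label{lem:cvx}
Let $B$ be $2$-convex with constant $\eta$.
\begin{enumerate}
\item[(a)] A finitely valued martingale $(\xi_n)$ in $B$ satisfies
$\sum_n\E\|\xi_{n+1}-\xi_n\|_B^2\le1/(2\eta)$.
\item[(b)] If $\hat u$ maximizes $h(u)=\langle u,z\rangle-\lambda\|u\|_B^2$
on a convex set $H$, where $\lambda>0$, then
$2\lambda\eta\|u-\hat u\|_B^2\le h(\hat u)-h(u)$ for all $u\in H$.
\end{enumerate}
\end{lem}

\begin{proof}
If $\zeta$ is a subgradient of $\|\cdot\|_B^2$ at $x$, then \eqref{eq:cvx}
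gives $\|y\|_B^2\ge\|x\|_B^2+\langle\zeta,y-x\rangle+2\eta\|y-x\|_B^2$. Take
$x=\xi_n$, $y=\xi_{n+1}$, average and sum to get (a). For (b), apply
\eqref{eq:cvx} to the right side of $h(\hat u)\ge h(\frac{u+\hat u}2)$.
\end{proof}

\begin{lem}\label{lem:select}
Let $P$ be a random orthogonal projection of rank at most $2^n$, and let
$\vartheta$ be a random vector with $|\vartheta|\le M$. Both may depend on
$g$. If each takes at most $2^{2^{n+5}}$ values, then
$$
 \E\big(|Pg|-8\cdot2^{n/2}\big)_+\le2^{-n},\qquad
 \E\langle\vartheta,g\rangle\le8\cdot2^{n/2}\E|\vartheta|+2^{-n}M.
$$
\end{lem}

\begin{proof}
For a fixed projection, concentration bounds the first expectation by
$\exp(-\frac{49}22^n)$. Summing over the possible values gives the first
claim. Apply it to the projection onto $\R\vartheta$ to get the second.
\end{proof}

\section{The contraction principle for moving metrics}\label{sec:contr}

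In the following statement each subset carries its own metric and its own
controls. The price is a term that records how much distances grow in
passing from a cell to its child.

\begin{thm}[Contraction principle]\label{thm:contr}
Let $T$ be finite and let $(\mathcal C_n)$ be an admissible sequence of
$T$. For each nonempty $S\subseteq T$, let $d_S$ be a pseudometric on $S$
with $D(S):=\diam(S,d_S)\le D_*$. Suppose that $0\le a\le2^{-2-1/\alpha}$
and $s_{n,S}\ge0$ satisfy
$$
 e_n(S',d_S)\le aD(S)+\sup_{x\in S'}s_{n,S}(x)
 \quad\text{for all }n\ge0,\ \varnothing\ne S'\subseteq S\subseteq T.
$$
Then there are increasing partitions $\mathcal S_n$ that refine
$\mathcal C_n$, with $\mathcal S_0=\{T\}$ and
$|\mathcal S_n|\le2^{2^{n+2}}$, such that for all $x\in T$ and $p\ge1$
$$
 \Bigg[\sum_{n\ge0}\big(2^{n/\alpha}D(S_n(x))\big)^p\Bigg]^{1/p}\lesssim
 D_*+\Bigg[\sum_{n\ge0}\big(2^{n/\alpha}\{s_{n,S_n(x)}(x)+r_n(x)\}\big)^p\Bigg]^{1/p}.
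$$
Here $r_n(x):=\sup_{y,z\in S_{n+1}(x)}\{d_{S_{n+1}(x)}(y,z)-d_{S_n(x)}(y,z)\}$,
and the constant depends only on $\alpha$.
\end{thm}

If $d_S$ does not depend on $S$, then $r_n=0$ and we recover
\cite[Theorem 3.1]{vH18} for finite sets. The proof adapts the second proof
given there. The real work will lie in finding controls $s_{n,S}$ that
remain summable when the metric moves.

\begin{proof}
We may assume $s_{n,S}\le D_*$. Put $q=2^{-2/\alpha}$. Given
$S\in\mathcal S_n$, sort its points according to the largest
$i\in\{0,\ldots,n\}$ for which $s_{n,S}(x)\le q^iD_*$. On the class of $x$,
the function $s_{n,S}$ is at most $q^{-1}s_{n,S}(x)+q^nD_*$. Use the
hypothesis to cut each class into fewer than $2^{2^n}$ pieces, and
intersect these with the cells of $\mathcal C_{n+1}$. This defines
$\mathcal S_{n+1}$. It increases $\log_2|\mathcal S_n|$ by at most
$\log_2(n+1)+2^n+2^{n+1}\le2^{n+2}$, and
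$$
 D(S_{n+1}(x))\le2aD(S_n(x))+2q^{-1}s_{n,S_n(x)}(x)+2q^nD_*+r_n(x).
$$
Multiply by $2^{(n+1)/\alpha}$ and take $\ell^p$-norms over $n\le n_0$. As
$2^{1+1/\alpha}a\le\frac12$, the first term on the right can be absorbed.
Finally let $n_0\to\infty$.
\end{proof}

\section{Quadratic processes on $2$-convex bodies}\label{sec:convex}

\subsection{Statement of results}

In this section $A_1,\ldots,A_m$ are arbitrary symmetric matrices and
$B\subset\R^d$ is $2$-convex with constant $\eta$.

\begin{thm}\label{thm:main}
Let $\theta\in[0,1]$, and let $N$ be a seminorm such that
\begin{equation}\label{eq:N}
 \|u\|_w\le N(u)\,N(w)^\theta\,\|w\|_B^{1-\theta}\quad\text{for all }u,w.
\end{equation}
Then for every $T\subseteq B$
$$
 \E\sup_{x\in T}\langle x,Xx\rangle\lesssim
 \frac1\eta\sup_{w\in B}\E\|Xw\|_*
 +\eta^{-(1-\theta)/2}\,\gamma_{2+2\theta,2}(T,N)^{1+\theta}.
$$
If $B=B_2^d$, the supremum over $w$ may be restricted to $T$.
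\end{thm}

For positive semidefinite coefficients we may take $\theta=1$ and
$N=\nnn{\cdot}$. With $T=B$, the majorizing measure theorem then gives
\begin{equation}\label{eq:dream}
 \E\sup_{x\in T}\langle x,Xx\rangle\lesssim_\eta
 \sup_{w\in T}\gamma_2(T,\|\cdot\|_w)+\gamma_{4,2}(T,\nnn{\cdot})^2,
\end{equation}
where the constant depends on $\eta$. This is the stronger bound
contemplated in \cite[section 7.2]{vH18}. At the other extreme, $\theta=0$
and $N=\|\cdot\|_\sim$ satisfy \eqref{eq:N} for all coefficients.

\begin{cor}\label{cor:main}
Inequality \eqref{eq:intro1} holds. In particular, for all symmetric $A_k$,
$$
 \E\|X\|\lesssim\Big\|\sum_kA_k^2\Big\|^{1/2}
 +\E\Big\|\sum_kA_khh^*A_k\Big\|^{1/2},
$$
where $h$ is a standard Gaussian vector in $\R^d$.
\end{cor}

\begin{proof}
By polarization, $\sup_{u,w\in B}\langle u,Xw\rangle\le
2\sup_{x\in B}|\langle x,Xx\rangle|$. Apply Theorem~\ref{thm:main} to
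$\pm X$ with $\theta=0$, and use \eqref{eq:g22}. For $B=B_2^d$, use
\eqref{eq:dualsud}.
\end{proof}

The last inequality is the one from which Lata{\l}a's conjecture is
conditionally derived in \cite[section 7.4]{vH18}.

\subsection{Interpolation along a martingale}

It suffices to prove Theorem \ref{thm:main} for finite $T$. Let $\xi$ be a
measurable maximizer of $\langle x,Xx\rangle$ on $T$. After discarding
points, we may assume that $\xi$ takes each value in $T$ with positive
probability. Put
$$
 \ell:=\sup_{w\in B}(\E\|Xw\|_*^2)^{1/2}\asymp\sup_{w\in B}\E\|Xw\|_*,
 \qquad\lambda:=\ell/\eta,
$$
and assume $\ell>0$. Note that $\|u\|_w\le\ell$ for $u,w\in B$. For nonempty
$S\subseteq T$ let
$$
 b_S:=\E[\xi\mid\xi\in S],\qquad d_S(x,y):=\|x-y\|_{b_S},\qquad
 D(S):=\diam(S,d_S)\le2\ell .
$$
Write $\bar S:=\conv S$ and
$\bar S(x,s):=\{u\in\bar S:\|u-x\|_{b_S}\le s\}$.

Let $X'$ be an independent copy of $X$, and let $\E'$ denote expectation
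over $X'$ alone. For compact $H\subseteq B$, $x\in S$ and $t>0$, define
\begin{align*}
 V_w(H)&:=\E'\max_{u\in H}\{\langle u,X'w\rangle-\lambda\|u\|_B^2\},\\
 K_S(t,x)&:=\max_{s\ge0}\{V_{b_S}(\bar S(x,s))-ts\}.
\end{align*}
The second maximum is attained by upper semicontinuity, at some
$s_S(t,x)\le D(S)$. Apart from signs, $K_S$ is a localized form of the
interpolation functional in \cite[section 6.1]{vH18}. The new ingredient is
the penalty $\lambda\|u\|_B^2$, which makes $V_w$ smooth in $w$. Testing
$s=0$ and $s=D(S)$, we see that
\begin{equation}\label{eq:K}
 -\lambda\le K_S(t,x)\le\ell,\qquad V_{b_S}(\bar S)\le K_S(t,x)+tD(S).
\end{equation}

The penalty does not affect the usual growth argument.

\begin{lem}\label{lem:entropy}
There is a universal constant $C_1$ such that for $S'\subseteq S\subseteq T$,
$n\ge0$ and $a>0$
$$
 e_n(S',d_S)\le C_1aD(S)+C_1\sup_{x\in S'}s_S(a2^{n/2},x).
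$$
\end{lem}

\begin{proof}
Write $e=e_n(S',d_S)$, $t=a2^{n/2}$, $r=\sup_{x\in S'}s_S(t,x)$ and
$V=V_{b_S}$. Assume $e>0$, and choose $J=2^{2^n}$ points $x_i\in S'$ at
mutual distances greater than $e/2$. Let $H_i=\bar S(x_i,s_S(t,x_i))$ and
$$
 Y_i=\max_{u\in H_i}\{\langle u-x_i,X'b_S\rangle-\lambda\|u\|_B^2\}.
$$
Each $Y_i$ is an $r$-Lipschitz function of the underlying Gaussian vector.
By \eqref{eq:K}, its mean is $V(H_i)\ge K_S(t,x_i)\ge V(\bar S)-tD(S)$.
Sudakov's inequality and concentration yield, for a universal $c>0$,
\begin{align*}
 V(\bar S)&\ge\E'\max_i\{\langle x_i,X'b_S\rangle+Y_i\}\\
 &\ge ce\sqrt{\log J}+V(\bar S)-tD(S)-r\sqrt{2\log J}.
\end{align*}
The claim follows on rearranging.
\end{proof}

Fix $a=2^{-5/2}/C_1$ and $t_n=a2^{n/2}$. Let $(\mathcal S_n)$ be any
increasing sequence of partitions that starts at $\{T\}$ and eventually
consists of singletons. Then $\xi_n:=b_{S_n(\xi)}$ is a martingale that is
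eventually equal to $\xi$. We put $\delta_n:=\xi_{n+1}-\xi_n$ and
$$
 D_n:=D(S_n(\xi)),\qquad s_n:=s_{S_n(\xi)}(t_n,\xi),\qquad
 R_n:=\max_{y,z\in S_n(\xi)}\|y-z\|_{\delta_n}.
$$
The sums $\mathcal D:=\sum_n2^{n/2}\E D_n$ and
$\mathcal R:=\sum_n2^{n/2}\E R_n$ have finitely many nonzero terms. The
next lemma is the key step.

\begin{lem}\label{lem:interp}
For every $0<\varepsilon<1$
$$
 \sum_{n\ge0}2^{n/2}\E s_n\lesssim
 \frac{\ell}{\varepsilon\eta}+\mathcal R+\varepsilon\mathcal D .
$$
\end{lem}

\begin{proof}
Fix $n$, and write $S=S_n(\xi)$, $S'=S_{n+1}(\xi)$ and
$K_n=K_S(t_n,\xi)$. Let $\hat u$ be the unique maximizer on $\bar S$ of
$h(u)=\langle u,X'\xi_n\rangle-\lambda\|u\|_B^2$. For $u\in\bar S$, Young's
inequality and Lemma \ref{lem:cvx}(b) give
$$
 \langle u-\hat u,X'\delta_n\rangle
 \le\varepsilon\{h(\hat u)-h(u)\}
 +\frac{\|X'\delta_n\|_*^2}{8\varepsilon\lambda\eta}.
$$
Add $h(u)+\langle\hat u,X'\delta_n\rangle$ to both sides, maximize over
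$H:=\overline{S'}(\xi,s_{n+1})\subseteq\bar S$, and apply $\E'$. As
$\lambda\eta=\ell$, we obtain
$$
 V_{\xi_{n+1}}(H)\le(1-\varepsilon)V_{\xi_n}(H)+\varepsilon V_{\xi_n}(\bar S)
 +\E'\langle\hat u,X'\delta_n\rangle+\frac{\ell}{8\varepsilon}\|\delta_n\|_B^2.
$$
The triangle inequality shows that $H\subseteq\bar S(\xi,s_{n+1}+R_n)$.
Hence
$$
 V_{\xi_n}(H)\le K_n+t_n(s_{n+1}+R_n),\qquad
 V_{\xi_n}(\bar S)\le K_n+t_nD_n .
$$
Since $K_{n+1}=V_{\xi_{n+1}}(H)-t_{n+1}s_{n+1}$, it follows that
$$
 (t_{n+1}-t_n)s_{n+1}\le K_n-K_{n+1}+t_n(R_n+\varepsilon D_n)
 +\E'\langle\hat u,X'\delta_n\rangle+\frac{\ell}{8\varepsilon}\|\delta_n\|_B^2.
$$
Now $\hat u$ depends only on $X'$ and $S_n(\xi)$, while
$\E[\delta_n\mid S_n(\xi)]=0$. The term containing $\hat u$ therefore has
mean zero. Take expectations and sum over $n$, using \eqref{eq:K}, Lemma
\ref{lem:cvx}(a) and $s_0\le2\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

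Let $(\mathcal C_n)$ be an admissible sequence of $T$. We may assume that
it eventually consists of singletons. By Lemma \ref{lem:entropy}, Theorem
\ref{thm:contr} applies with $\alpha=2$ and
$s_{n,S}=C_1s_S(t_n,\cdot)$. Let $(\mathcal S_n)$ be the resulting
partitions. As $r_n(\xi)\le R_n$, the case $p=1$ and Lemma \ref{lem:interp}
give
$$
 \mathcal D\lesssim\ell+\sum_n2^{n/2}\E s_n+\mathcal R
 \lesssim\frac{\ell}{\varepsilon\eta}+\mathcal R+\varepsilon\mathcal D.
$$
Choosing a small universal $\varepsilon$ yields
$\mathcal D\lesssim\ell/\eta+\mathcal R$.

Next, let
$$
 \vartheta_n:=Q(\xi_{n+1},\xi_{n+1})-Q(\xi_n,\xi_n)
 =2Q(\delta_n,\xi_n)+Q(\delta_n,\delta_n).
$$
This vector takes at most $2^{2^{n+3}}$ values, and $|\vartheta_n|\le2\ell$.
As $\delta_n$ is a difference of two points of $\conv S_n(\xi)$, we also
have $|\vartheta_n|\le2D_n+R_n$. Since $\xi_0$ is nonrandom, Lemma
\ref{lem:select} gives
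$$
 \E\langle\xi,X\xi\rangle=\sum_n\E\langle\vartheta_n,g\rangle
 \lesssim\ell+\mathcal D+\mathcal R\lesssim\frac\ell\eta+\mathcal R.
$$

It remains to bound $\mathcal R$. By \eqref{eq:N},
$R_n\le\diam(C_n(\xi),N)^{1+\theta}\|\delta_n\|_B^{1-\theta}$. H\"older's
inequality and Lemma \ref{lem:cvx}(a) show that
$$
 \mathcal R\le\Bigg[\sup_{x\in T}\sum_n2^{n/(1+\theta)}
 \diam(C_n(x),N)^2\Bigg]^{(1+\theta)/2}(2\eta)^{-(1-\theta)/2}.
$$
Optimizing over $(\mathcal C_n)$ proves the inequality.

If $B=B_2^d$, run the same proof with $\ell^2=\sup_{w\in T}\E|Xw|^2$. Only
the bound on $\sum_n\E|X'\delta_n|^2$ in Lemma \ref{lem:interp} involves
points $w\notin\conv T$. This sum is at most $\ell^2$ by orthogonality of
martingale increments. \qed

\section{The spectral norm}\label{sec:spec}

\subsection{Statement of results}

We now allow rectangular coefficients $A_k\in\R^{d_1\times d_2}$. Put
$d_3=m$ and consider the trilinear form
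$$
 \tau(x,y,a):=\sum_ka_k\langle x,A_ky\rangle .
$$
Let $\tau_i(z)$ be the matrix obtained by fixing the $i$th argument equal
to $z$. With $h_i$ standard Gaussian in $\R^{d_i}$, define
$$
 \sigma_i:=\sup_{|z|\le1}\|\tau_i(z)\|_{\HS},\qquad
 M_i:=\E\|\tau_i(h_i)\|,\qquad
 W_i:=\sup_n2^{n/2}e_n(B_2^{d_i},\|\tau_i(\cdot)\|).
$$
Thus $\sigma_1^2=\|\sum_kA_kA_k^*\|$, $\sigma_2^2=\|\sum_kA_k^*A_k\|$,
$\sigma_3=v(X)$, $M_3=\E\|X\|$ and $W_3=W(X)$.

\begin{thm}\label{thm:spec}
For every family $(A_k)$,
\begin{equation}\label{eq:oneside}
 \E\|X\|\lesssim\sigma_1+\sigma_2+\min(W_1,W_2).
\end{equation}
Moreover, for all $i,j\in\{1,2,3\}$,
\begin{equation}\label{eq:sym}
 M_i+\sigma_i\asymp\sigma_1+\sigma_2+\sigma_3+W_j .
\end{equation}
In particular, \eqref{eq:intro2} holds.
\end{thm}

Corollary \ref{cor:main}, applied to the symmetric dilation of $X$, gives
\eqref{eq:oneside} with a maximum in place of the minimum. That is not
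enough for \eqref{eq:sym}, so we need a second argument. It again chains
along a martingale, but the filtration now also reveals a few coordinates
of $g$.

\subsection{Proof of Theorem \ref{thm:spec}}

For a matrix $L$, let $\mu_k(L)$ be the average of its $k$ largest singular
values, padded with zeros if necessary. This is a norm, being a multiple of
a Ky Fan norm. It decreases in $k$, so Hardy's inequality gives
\begin{equation}\label{eq:hardy}
 \sum_{n\ge1}2^n\mu_{2^n}(L)^2\le2\sum_{k\ge1}\mu_k(L)^2\le8\|L\|_{\HS}^2.
\end{equation}

\begin{lem}\label{lem:ell}
Let $P$ project onto $k$ leading right singular vectors of
$L:\R^m\to\R^{d}$ (with $P=I$ if $k\ge m$). Then $\|L(I-P)\|\le\mu_k(L)$,
and $LPB_2^m$ has a $\mu_k(L)$-net with at most $6^k$ points.
\end{lem}

\begin{proof}
The first claim is clear. Assume $\mu=\mu_k(L)>0$, and let $\lambda_i$,
$i\le k$, be the semiaxes of $LPB_2^m$. Within its span, the
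$\mu/2$-neighborhood of this ellipsoid lies in the ellipsoid with semiaxes
$2\lambda_i+\mu$. Comparing volumes, a $\mu$-separated subset has at most
$\prod_{i\le k}(4\lambda_i/\mu+2)$ points. This is at most $6^k$ by the
arithmetic-geometric mean inequality.
\end{proof}

\begin{proof}[Proof of \eqref{eq:oneside}]
By symmetry it suffices to treat $W_1$. Put $N=\|\tau_1(\cdot)\|$ and
$\sigma=\sigma_1+\sigma_2$. Let $T_1,T_2$ be finite $\frac14$-nets of the
unit spheres, and let $(x,y)$ be a measurable maximizer of
$\langle x,Xy\rangle$ on $T_1\times T_2$. Then $\|X\|\le2\tau(x,y,g)$. By
\eqref{eq:g22}, there is an admissible sequence of $T_1$ such that
$\sum_n2^n\diam(C_n(x),N)^2\lesssim W_1^2$ for all $x$ (up to an
arbitrarily small error, which we suppress).

\emph{The filtration.} We construct finite $\sigma$-fields $\mathcal F_n$,
with $\mathcal F_0$ trivial. Write $x^n=\E[x|\mathcal F_n]$ and
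$y^n=\E[y|\mathcal F_n]$, and let $x^{-1}=0$, $y^{-1}=0$.

For $n\ge2$, let $L_n=\tau_1(x^{n-2}):\R^m\to\R^{d_2}$, and let $P_n$ be the
projection of Lemma~\ref{lem:ell} for $k=2^n$. Put $\rho_n=8\cdot2^{n/2}$.
Dilate the net of that lemma by $\rho_n$, and let $z_n$ be its point
nearest to $L_nP_ng$. Then
\begin{equation}\label{eq:z}
 |L_nP_ng-z_n|\le\rho_n\mu_{2^n}(L_n)+\sigma(|P_ng|-\rho_n)_+.
\end{equation}
Define $z_n'$ in the same way from $\tau_2(y^{n-2})$. For $n\ge1$, let
$\mathcal F_n$ be generated by $\mathcal F_{n-1}$, $C_n(x)$, $z_{n+1}$ and
$z_{n+1}'$, and also by $(x,y)$ once $2^{2^n}\ge|T_1||T_2|$. Step $n$
multiplies the number of atoms by at most $2^{13\cdot2^n}$. Thus
$\mathcal F_n$ has at most $2^{2^{n+5}}$ atoms, and $(x^n,y^n)=(x,y)$ for
large $n$.

Put $\dot x^n=x^n-x^{n-1}$ and $\dot y^n=y^n-y^{n-1}$. Then
$\sum_{n\ge0}\E|\dot x^n|^2\le1$, and likewise for $y$. Telescoping gives
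$$
 \E\tau(x,y,g)=\sum_{n\ge1}\E\langle\vartheta_n,g\rangle
 +\sum_{n\ge2}\E\tau(x^{n-2},\dot y^n,g)
 +\sum_{n\ge2}\E\tau(\dot x^n,y^{n-2},g),
$$
where $\vartheta_n=\tau(\dot x^n,\dot y^n+\dot y^{n-1},\cdot)
+\tau(\dot x^{n-1},\dot y^n,\cdot)$.

\emph{The first sum.} We have $|\vartheta_n|\lesssim\sigma$ and
$$
 |\vartheta_n|\le N(\dot x^n)(|\dot y^n|+|\dot y^{n-1}|)
 +N(\dot x^{n-1})|\dot y^n|.
$$
Moreover $N(\dot x^0)\le\sigma$, and $N(\dot x^n)\le\diam(C_{n-1}(x),N)$ for
$n\ge1$. By Lemma~\ref{lem:select} and Cauchy--Schwarz, the first sum is
$\lesssim\sigma+W_1$.

\emph{The other two sums.} As $z_n$ is $\mathcal F_{n-1}$-measurable, it is
orthogonal to $\dot y^n$. So
$$
 \E\tau(x^{n-2},\dot y^n,g)=\E\langle\dot y^n,L_nP_ng-z_n\rangle
 +\E\langle(I-P_n)L_n^*\dot y^n,g\rangle.
$$
By \eqref{eq:z} and Lemmas \ref{lem:select} and \ref{lem:ell}, each term on
the right is at most $\rho_n\E[\mu_{2^n}(L_n)|\dot y^n|]+2^{1-n}\sigma$. Now
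$L_n=\E[\tau_1(x)|\mathcal F_{n-2}]$ and $\mu_{2^n}$ is a norm. Jensen's
inequality and \eqref{eq:hardy} therefore give
$$
 \sum_n2^n\E\mu_{2^n}(L_n)^2\le\E\sum_n2^n\mu_{2^n}(\tau_1(x))^2\le8\sigma^2.
$$
By Cauchy--Schwarz, the second sum is $\lesssim\sigma$. The third is
bounded in the same way, using $z_n'$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:sym}]
We have $M_3\ge\sup_{|x|\le1}\E|X^*x|\gtrsim\sigma_1$, and similarly
$M_3\gtrsim\sigma_2$. Also $M_3\gtrsim W_3$ by \eqref{eq:dualsud}. These
bounds and \eqref{eq:oneside} hold for every trilinear form, so we may
permute the arguments of $\tau$. With $\Sigma=\sigma_1+\sigma_2+\sigma_3$,
this gives
$$
 \Sigma+W_i\lesssim M_i+\sigma_i\lesssim\Sigma+W_j
 \quad\text{whenever }i\ne j.
$$
All six quantities are thus comparable.
\end{proof}

\section{Explicit bounds}\label{sec:explicit}

\subsection{Statement of results}

We return to square matrices. In Theorem \ref{thm:free} and Lemma
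\ref{lem:kappa} they may be complex and self-adjoint. Let
$\Gamma(H):=\sum_{k=1}^mA_kHA_k$, and let $\kb(X)$ be the smallest constant
such that
\begin{equation}\label{eq:kappa}
 \sum_k\Big|\sum_iA_iGA_kw_i\Big|^2\le\kb(X)^4\|G\|^2\sum_i|w_i|^2
\end{equation}
for all $G\succeq0$ and all vectors $w_1,\ldots,w_m$. This is a variant of
the parameter $\kappa(X)\le\kb(X)$ of \cite{BKNPW26}, which involves only
$G=I$. It does not increase under compressions $X\mapsto PXP$. The
following estimates parallel those in \cite{BBvH23,BKNPW26}.

\begin{lem}\label{lem:kappa}
$\sup_{|a|\le1}\|\sum_ka_kA_k\|\le\kb(X)\le\min(\sigma(X),v(X))$.
\end{lem}

\begin{proof}
Inequality \eqref{eq:kappa} bounds the norm of the form
$\sum_{i,k}\langle A_iu_k,GA_kw_i\rangle$. Taking $G=I$ and $u_k=w_k=a_kx$
gives the first claim, and Cauchy--Schwarz gives $\kb\le\sigma$. Next, the
$r$th coordinate of $\sum_iA_iGA_kw_i$ is $\Tr[A_kH_rG]$, where
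$H_r=\sum_iw_ie_r^*A_i$. So the left side of \eqref{eq:kappa} is at most
$$
 v^2\|G\|^2\sum_r\|H_r\|_{\HS}^2
 =v^2\|G\|^2\sum_j\Big\|\sum_i(w_i)_jA_i\Big\|_{\HS}^2
 \le v^4\|G\|^2\sum_i|w_i|^2.\qedhere
$$
\end{proof}

For a nonrandom self-adjoint matrix $A_0$, define
$$
 \Lambda(A_0):=\inf_{Z\succ0}\lmax(A_0+Z+\Gamma(Z^{-1})).
$$
Lehner's formula \cite{Leh99} (see also \cite{BKNPW26}) states that
$\|A_0\otimes1+X_{\rm free}\|=\max_\pm\Lambda(\pm A_0)$. Taking
$Z=\sigma(X)I$ shows that $\Lambda(0)\le2\sigma(X)$.

\begin{thm}\label{thm:free}
We have $\E\lmax(A_0+X)\le\Lambda(A_0)+(2+2\sqrt{2\log d})\,\kb(X)$, and
$$
 \E\|A_0+X\|\le\|A_0\otimes1+X_{\rm free}\|+(4+2\sqrt{2\log d})\,\kb(X).
$$
\end{thm}

A diagonal matrix with independent standard Gaussian entries shows that the
order $\sqrt{\log d}$ is optimal. To eliminate the dimension, let
$$
 \kb_r:=\min\{\kb(PXP):P\text{ is an orthogonal projection of corank}<r\}.
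$$

\begin{thm}\label{thm:dimfree}
For arbitrary real symmetric $A_k$,
$$
 \E\|X\|\lesssim\sigma(X)+\sup_{r\ge1}\kb_r\sqrt{\log(r+1)}.
$$
\end{thm}

For independent entries, the bound $\kb\le v$ with coordinate projections
gives the sharp estimate of \cite{LvHY18}. The bound $\kb\le\sigma$ gives
the following, which contains \cite[Theorem 7.1]{vH18} as the case of rank
one.

\begin{cor}
Let $r_k$ be the dimension of the span of the ranges of $A_1,\ldots,A_k$.
Then
$$
 \E\|X\|\lesssim\max_k\Big\|\sum_{l\ge k}A_l^2\Big\|^{1/2}\sqrt{\log(r_k+1)}
 \le\Big\|\sum_kA_k^2\log(r_k+1)\Big\|^{1/2}.
$$
\end{cor}

\begin{proof}
If $r>r_m$, then $\kb_r=0$. Otherwise let $k$ be the first index with
$r_k\ge r$, and let $P$ annihilate exactly the span of the ranges of
$A_1,\ldots,A_{k-1}$. Then $\kb_r^2\le\|\sum_{l\ge k}A_l^2\|$. The term
$\sigma(X)$ is controlled by the first $k$ with $A_k\ne0$.
\end{proof}

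\subsection{Proof of Theorem \ref{thm:free}}

We follow a smoothed version of Lehner's formula along a Brownian motion.
Potentials that come from free probability were used for algorithmic and
discrepancy problems in \cite{WLZ26,Kat26}. Our regularization is chosen so
that its own first-order condition controls the It\^o correction.

Write $\kb=\kb(X)$, and assume $\kb>0$. Fix $\beta>0$, and put
$\tilde\Gamma(H)=\Gamma(H)+\kb^2H$ and $f(H)=\beta^{-1}\log\Tr e^{\beta H}$.
For $0\le t<1$ and self-adjoint $Y$, let $s=1-t$ and
$$
 \Phi(t,Y):=\min_{Z\succ0}f\big(Y+Z+s\tilde\Gamma(Z^{-1})\big).
$$
Write $G=Z^{-1}$, let $H$ be the argument of $f$, and let
$\rho=e^{\beta H}/\Tr e^{\beta H}\succ0$. The objective tends to infinity as
$Z$ leaves compact subsets of the positive definite cone. As $f$ is convex,
its Hessian in a direction $\Delta\ne0$ is at least
$2s\kb^2\Tr[\rho\,G\Delta G\Delta G]>0$. So the minimizer is unique, and it
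is smooth in $(t,Y)$ by the implicit function theorem. Thus $\Phi$ is
smooth. It is also $1$-Lipschitz in $Y$, and $\Phi(t,Y)\ge\lmax(Y)$.

From now on $Z$ is the minimizer. The first-order condition reads
\begin{equation}\label{eq:foc}
 \rho=sG\tilde\Gamma(\rho)G=sG\Gamma(\rho)G+s\kb^2G\rho G.
\end{equation}
Both terms on the right are positive semidefinite. Consequently
\begin{equation}\label{eq:foc2}
 \Tr[\rho\,\Gamma(G^2)]\le\frac1s,\qquad
 G\rho G\preceq\frac{\rho}{s\kb^2},\qquad
 \|G\|^2\le\frac1{s\kb^2}.
\end{equation}
The last bound follows by testing the second on an eigenvector of $G$.

We first note that
$\partial_t\Phi=-\Tr[\rho\,\tilde\Gamma(G)]\le-\Tr[\rho\,\Gamma(G)]$. To
bound $\Phi(t,Y+\varepsilon A_k)$, use the competitor $Z-\varepsilon A_k$.
The argument of $f$ becomes
$$
 H+\varepsilon U_k+\varepsilon^2s\tilde\Gamma(GA_kGA_kG)+O(\varepsilon^3),
 \qquad U_k:=s\tilde\Gamma(GA_kG).
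$$
The Golden--Thompson inequality gives
$f(H+\Delta)\le f(H)+\beta^{-1}\log\Tr[\rho e^{\beta\Delta}]$. We thus have
a smooth upper bound that is exact at $\varepsilon=0$. Comparing
second-order terms and using \eqref{eq:foc},
$$
 \frac12\partial_{A_k}^2\Phi\le\Tr[\rho A_kGA_k]+\frac\beta2\Tr[\rho U_k^2].
$$
Summed over $k$, the first terms on the right cancel the time derivative.

To estimate the second terms, apply \eqref{eq:kappa} with $w_i=GA_ix$ to
each column $x$ of $\rho^{1/2}$. Together with \eqref{eq:foc2}, this gives
$$
 \sum_k\|s\Gamma(GA_kG)\rho^{1/2}\|_{\HS}^2
 \le s^2\kb^4\|G\|^2\Tr[\rho\,\Gamma(G^2)]\le\kb^2.
$$
Again by \eqref{eq:foc2},
$$
 \sum_k\|s\kb^2GA_kG\rho^{1/2}\|_{\HS}^2
 =s^2\kb^4\Tr[G\rho G\,\Gamma(G^2)]\le\kb^2.
$$
Hence $\sum_k\Tr[\rho U_k^2]\le4\kb^2$, and we conclude that
$$
 \partial_t\Phi+\frac12\sum_k\partial_{A_k}^2\Phi\le2\beta\kb^2.
$$

Let $Y_t=A_0+\sum_kB_k(t)A_k$, where the $B_k$ are independent Brownian
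motions. It\^o's formula gives
$\E\lmax(Y_t)\le\Phi(0,A_0)+2\beta\kb^2$ for $t<1$, and we may let
$t\uparrow1$. Testing $\Phi(0,A_0)$ with $Z+\kb I$ for arbitrary $Z\succ0$
shows that
$$
 \Phi(0,A_0)\le\Lambda(A_0)+2\kb+\beta^{-1}\log d.
$$
Optimizing over $\beta$ proves the first claim. Finally, the two variables
$\lmax(\pm(A_0+X))$ are $\kb$-Lipschitz functions of $g$ by Lemma
\ref{lem:kappa}. The mean of their maximum therefore exceeds the larger
mean by at most $\kb\sqrt{2\log2}\le2\kb$. \qed

\subsection{Proof of Theorem \ref{thm:dimfree}}

As in \cite{LvHY18}, we split $X$ into a band and a remainder. Here the
blocks are subspaces chosen from the covariance. Write $\sigma=\sigma(X)$,
$K=\sup_r\kb_r\sqrt{\log(r+1)}$ and $N_n=2^{8^n}$.

\emph{Choice of subspaces.} We construct $\{0\}=E_0\subseteq
E_1\subseteq\cdots$ with $\dim E_n\le N_n$ and $E_n=\R^d$ for large $n$. The
projections $P_n$ onto $E_n$ and $P_n^\perp=I-P_n$ will satisfy
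\begin{equation}\label{eq:flag}
 \kb(P_{n+1}^\perp XP_{n+1}^\perp)\le\kb_{N_n},\qquad
 v(P_nXP_{n+1}^\perp)\le\sigma N_n^{-2}.
\end{equation}
If $N_{n+1}\ge d$, take $E_{n+1}=\R^d$. Otherwise, the first property is
achieved by adding fewer than $N_n$ dimensions to $E_n$. For the second,
note that the covariance of the entries of $P_nX$ has trace at most
$N_n\sigma^2$. So at most $N_n^5$ of its eigenvalues exceed
$\sigma^2N_n^{-4}$. The corresponding eigenvectors are matrices of rank at
most $N_n$, and it suffices to add their row spaces. In total,
$\dim E_{n+1}\le2N_n+N_n^6\le N_{n+1}$.

Put $\Pi_0=0$ and $\Pi_n=P_n-P_{n-1}$. Then $X=Y+U+U^*$, where
$$
 Y=\sum_{|i-j|\le1}\Pi_iX\Pi_j,\qquad U=\sum_n\Pi_nXP_{n+1}^\perp.
$$

\emph{The band.} Let $X_n=(\Pi_n+\Pi_{n+1})X(\Pi_n+\Pi_{n+1})$. Then
$$
 Y=\sum_{n\text{ even}}X_n+\sum_{n\text{ odd}}X_n-\sum_n\Pi_nX\Pi_n .
$$
Each of the three sums is a block diagonal part of $X$. Hence
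$\|Y\|\le3\max_n\|X_n\|$ and $\sigma(Y)\le3\sigma$. The matrix $X_n$ acts in
dimension at most $N_{n+1}$, and $\kb(X_n)\lesssim8^{-n/2}K$ by
\eqref{eq:flag}. Theorem \ref{thm:free} gives $\E\|X_n\|\lesssim\sigma+K$.
The standard deviation of $\|X_n\|$ is at most $\kb(X_n)$, which is
summable. Therefore $\E\|Y\|\lesssim\sigma+K$.

\emph{The remainder.} Choose an orthonormal basis $(e_i)$ adapted to the
chain $(E_n)$, and let $u_i=U^*e_i$. Both $u_i$ and $Ue_i$ are projections
of $Xe_i$, so $\E|u_i|^2\le\sigma^2$ and $\E|Ue_i|^2\le\sigma^2$. If $e_i$
lies in the range of $\Pi_n$, then $i\le N_n$, so \eqref{eq:flag} gives
$\|\mathrm{Cov}(u_i)\|\le\sigma^2i^{-4}$. It follows that
$$
 \|\E U^2\|\le\sum_i\|\E[(Ue_i)u_i^*]\|\le\sum_i\sigma^2i^{-2}\le2\sigma^2.
$$
As $\sigma(U+U^*)=\sigma(X-Y)\le4\sigma$, we obtain
$$
 \E UU^*\preceq\E(U+U^*)^2-\E U^2-\E(U^*)^2\preceq20\sigma^2I.
$$
The entries of $UU^*$ are $\langle u_i,u_j\rangle$. Writing $u_i=L_ig$, we
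have
$$
 \mathrm{Var}\langle u_i,u_j\rangle\le2\|L_i^*L_j\|_{\HS}^2
 \le2\sigma^4\max(i,j)^{-4}.
$$
Thus $\E\|UU^*-\E UU^*\|_{\HS}\lesssim\sigma^2$, and so
$\E\|U\|^2\lesssim\sigma^2$. \qed

\section{Discussion}\label{sec:disc}

We close with two examples that mark the limits of our results. The first
shows that \eqref{eq:dream}, which holds for every $2$-convex body $T$,
fails for general sets.

\begin{prop}
For every integer $L\ge2$ there are positive semidefinite coefficients and
a finite set $T$ such that
$$
 \E\sup_{x\in T}\langle x,Xx\rangle\ge L,\qquad
 \sup_{w\in T}\gamma_2(T,\|\cdot\|_w)+\gamma_{4,2}(T,\nnn{\cdot})^2\lesssim1.
$$
\end{prop}

\begin{proof}
Let $k_j=L^{4j}$ for $j\ge1$, and $k_0=0$. Consider words
$\varepsilon=(\varepsilon^1,\ldots,\varepsilon^L)$ with
$\varepsilon^j\in\{\pm1\}^{k_j}$, and their prefixes
$\pi_j=(\varepsilon^1,\ldots,\varepsilon^{j-1})$. For each prefix $\pi$ of
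length $j-1$, take new orthonormal vectors $e_\pi$ and $f_{\pi,i}$,
$i\le k_j$. Put
$$
 z_{\pi,i}=k_j^{-1/2}(L^{1/2}e_\pi+L^{-1/2}f_{\pi,i}),\qquad
 X=\sum_{\pi,i}g_{\pi,i}z_{\pi,i}z_{\pi,i}^*.
$$
Let $T$ consist of the vectors
$x(\varepsilon)=\sum_j(e_{\pi_j}+\sum_i\varepsilon_i^jf_{\pi_j,i})$. Then
$$
 \langle x(\varepsilon),Xx(\varepsilon)\rangle=\sum_{j\le L}Z_j,\qquad
 Z_j=\frac1{k_j}\sum_ig_{\pi_j,i}(L+L^{-1}+2\varepsilon_i^j).
$$
Choosing successively $\varepsilon_i^j=\mathrm{sign}(g_{\pi_j,i})$ gives
$\E Z_j=2\E|g_1|\ge1$, which proves the first claim.

Now fix $w=x(\varepsilon)$. If the word of $u\in T$ first differs from
$\varepsilon$ in block $J$, then
$$
 \langle u,Xw\rangle\le\sum_j|Z_j|+\frac4{k_J}\sum_i|g_{\pi_J,i}|.
$$
Here $\E|Z_j|\le4Lk_j^{-1/2}$, and the average of the $|g_{\pi_J,i}|$ has
mean and standard deviation at most $1$ and $k_J^{-1/2}$. Hence
$\E\sup_{u\in T}\langle u,Xw\rangle\lesssim1$. By the majorizing measure
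theorem, $\gamma_2(T,\|\cdot\|_w)\lesssim1$.

Finally, for $2k_j<2^n\le2k_{j+1}$, partition $T$ according to the first
$j$ blocks, and use singletons when $2^n>2k_L$. This sequence is
admissible. Two points that share $j$ blocks satisfy
$$
 \nnn{x-y}^2\lesssim L^{-1}k_{j+1}^{-1/2}+\sum_{l\ge j+2}Lk_l^{-1/2}
 \lesssim L^{-1}k_{j+1}^{-1/2}.
$$
Thus each $j<L$ contributes $O(1/L)$ to $\gamma_{4,2}(T,\nnn{\cdot})^2$.
\end{proof}

For positive semidefinite coefficients, \cite[Corollary 7.4]{vH18} states
that
$$
 \E\|X\|\lesssim\sigma(X)+\sup_n2^{n/2}e_n(B_2^d,\nnn{\cdot})^2.
$$
The second example shows that this is false in general, so $\nnn{\cdot}$
must be replaced, as it is in Theorem \ref{thm:main}. It also shows that
$v(X)$ is needed in \eqref{eq:intro2}.

\begin{prop}
For all large $m$ there are diagonal matrices $A_1,\ldots,A_m$ with
$\E\|X\|\gtrsim\sqrt{\log m}$ and
$$
 \sigma(X)+W(X)+\sup_n2^{n/2}e_n(B_2^d,\nnn{\cdot})^2\lesssim1.
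$$
This holds even if the nets are required to lie in $B_2^d$.
\end{prop}

\begin{proof}
Let $\mathcal E\subset\R^m$ be the ellipsoid with semiaxes $k^{-1/2}$. It
satisfies $e_n(\mathcal E)\lesssim2^{-n/2}$ by \cite[section 2.5]{Tal14}.
Choose a finite symmetric set $\{a_i\}\subset\mathcal E$ whose convex hull
$\mathcal K$ contains $\frac12\mathcal E$. Let $X$ be diagonal, with entry
$\langle a_i,g\rangle$ at each position $(i,j)$, $j\le m^2$. Then
$\sigma(X)\le1$ and $\E\|X\|\gtrsim\sqrt{\log m}$. Also
$W(X)\le\sup_n2^{n/2}e_n(\mathcal E)\lesssim1$.

For $x\in B_2^d$ we have $Q(x,x)=\sum_{i,j}x_{ij}^2a_i\in\mathcal K$. In
particular $e_0(B_2^d,\nnn{\cdot})\le1$. For $n\ge1$, take a net of
$\mathcal K$ in $\mathcal K$ with fewer than $2^{2^{n-1}}$ points and
precision $O(2^{-n/2})$. Let $z$ be its point nearest to $Q(x,x)$, and fix
a representation $-z=\sum_ip_ia_i$ as a convex combination. For a unit
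vector $\omega\in\R^{m^2}$, define the unit vector
$y_{ij}=\sqrt{p_i}\,\omega_j$. Then
$$
 Q(x-y,x-y)=Q(x,x)-z-2H\omega,\qquad
 H\omega:=\sum_{i,j}\omega_jx_{ij}\sqrt{p_i}\,a_i,
$$
and $\|H\|_{\HS}\le1$. It remains to achieve $|H\omega|\le2^{-n/2}$ with
$\omega$ taken from a fixed list of at most $2^{2^{n-1}}$ vectors.

If $2^n\le m^2$, one of the first $2^n$ basis vectors will do. If
$2^n>m^2$, note that $H$ annihilates a unit vector supported on the first
$m+1$ coordinates. We may then use a $2^{-n/2}$-net of the unit sphere in
these coordinates. Its size is at most
$(3\cdot2^{n/2})^{m+1}\le2^{2^{n-1}}$ for large $m$.
\end{proof}

\begin{rem}
We have not determined the best dependence on $\eta$ in Theorem
\ref{thm:main}, and ours is worse than that of Theorem \ref{thm:vh}. In
addition, when $B$ is not Euclidean, our leading term involves all $w\in B$
rather than only $w\in T$. Theorem~\ref{thm:main} thus contains Theorem
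\ref{thm:vh}, up to the dependence on $\eta$, when $T=B$ or $B=B_2^d$. For
proper subsets of other bodies, we do not know whether the supremum can be
restricted to $T$.
\end{rem}

\end{document}
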